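\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}

\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Theorem}{Theorem}

\def\Xint#1{\mathchoice
   {\XXint\displaystyle\textstyle{#1}}%
   {\XXint\textstyle\scriptstyle{#1}}%
   {\XXint\scriptstyle\scriptscriptstyle{#1}}%
   {\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
   \!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
     \vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}

\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rin}{\rho_{\mathrm{in}}}

\title{Dissipative slowdown of mixing in the Rayleigh-Taylor instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

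\begin{document}
\maketitle

\begin{abstract}
We quantify how dissipation slows down the Rayleigh-Taylor mixing of two
miscible, viscous, incompressible fluids. The bound of Kalinin, Menon and Wu on
the growth constant refines to $\alpha\leqslant(1-\theta)(1-\delta)/2$, where
$\theta$ is the molecular mixing fraction and $\delta$ is the dissipated fraction
of the released energy. Our main result is that this slowdown occurs. In three
dimensions, for every Atwood number, every Schmidt number and every
$\delta\in(0,1)$, we construct classical solutions that start at rest, are
perturbed by a force vanishing in $L^2$ with the viscosity, and converge to an
explicit self-similar mixing layer. These layers saturate the bound as the Atwood
number tends to zero. Their spikes outrun their bubbles exactly when
$\delta>3/5$. The proof shows that a two-fluid closure with mass exchange is
realized by solutions of the full equations.
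\end{abstract}

\subsection*{Keywords.} Rayleigh-Taylor instability, molecular mixing, anomalous
dissipation, two-fluid models.

\section{Introduction}

When a fluid of density $\rho_+$ lies on top of a lighter fluid of density
$\rho_-$, gravity drives the two into each other. At large Reynolds numbers they
mix in a zone $\alpha_-Agt^2<z<\alpha_+Agt^2$, where $g$ is the gravitational
acceleration and $A=(\rho_+-\rho_-)/(\rho_++\rho_-)$ is the Atwood number. The
upper edge is formed by bubbles of light fluid and the lower edge by spikes of
heavy fluid. Experiments and simulations indicate that the zone is self-similar
also in its irreversible features: a fixed fraction of the fluid in it is mixed at
the molecular level, and a fixed fraction of the released potential energy is
dissipated, however small the diffusivity and the viscosity may
be~\cite{Youngs1991,Dimonte2004,Banerjee2020}.

Kalinin, Menon and Wu~\cite{KMW} proved a scale invariant upper bound on the
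growth of the zone, building on work of Menon and Otto on viscous
fingering~\cite{MO2005,MO2006}. Their bound has the observed scaling in time, but
they pointed out two discrepancies with experiments. Its constants are too large
by an order of magnitude. Moreover, its extremal profile has bubbles that are
faster than spikes, and the opposite is observed. They suggested that dissipation
is responsible for both. The weak solutions constructed by convex integration
in~\cite{GKS,GK} grow quadratically and dissipate energy. However, they concern
immiscible ideal fluids, and their bubbles are again faster than their spikes.

In this paper we show that viscosity and molecular diffusion can produce both
effects. We first bound the growth rate in terms of the amounts of dissipation and
molecular mixing. This is a short refinement of the argument in~\cite{KMW}. The
main work is the construction of classical solutions whose growth rate, mean
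profile, molecular mixing and viscous dissipation all have explicit self-similar
limits as the viscosity and the diffusivity vanish. The solutions are perturbed by
a force that tends to zero in the energy norm. We do not remove this force, and we
do not determine which amount of dissipation is selected by a random perturbation.

\subsection{The main model}
We consider the system
\begin{gather}
\rho_t+\bu\cdot\nabla\rho=\kappa\Delta\rho,\qquad \nabla\cdot\bu=0,
\label{eq:rho}\\
\rho(\bu_t+\bu\cdot\nabla\bu)-\kappa(\nabla\rho\cdot\nabla)\bu+\nabla p
+\rho g\mathbf e_z=\nabla\cdot(2\nu\rho D\bu)+\ff .
\label{eq:u}
\end{gather}
Here $\kappa$ is the diffusivity, $\nu$ is the kinematic viscosity, $D\bu$ is the
symmetric part of $\nabla\bu$, and $\ff$ is a perturbing force. The Schmidt number
is $\sigma=\nu/\kappa$. The domain is $[0,L]^{d-1}\times\R$, with points
$x=(y,z)$ and periodicity in $y$. We write $\bu=(\bv,w)$, where $w$ is the
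vertical velocity. The reference state is
\begin{equation}
\bu=0,\qquad \rho_0(z)=\rho_\pm\ \text{ for }\pm z>0,\qquad \rho_+>\rho_->0.
\end{equation}
A classical solution is a smooth solution with
$\rho_-\leqslant\rho\leqslant\rho_+$ such that $\bu$, $\rho-\rho_0$, $\ff$ and
their derivatives decay rapidly as $|z|\to\infty$, and $p$ grows at most linearly.

The model of~\cite{KMW} is the case $\kappa=1$, $\nu=0$, $\ff=0$. We fix $L$ and
$\sigma>0$ and let $\kappa\to0$. After rescaling, this is the limit of a large
P\'eclet number, for which the $L$-independent estimates of~\cite{KMW} are
designed.

The construction has three levels. At the coarsest level, the mixing zone
consists of a rising and a falling fluid that share a pressure and entrain each
other. This is a two-fluid closure of the kind used by Youngs~\cite{Youngs1989},
and we solve it explicitly (Section~\ref{sec:layers}). At the second level, the
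two fluids are arranged in thin vertical fingers, and the entrainment is produced
by a variable diffusivity across the fingers (Section~\ref{sec:fingers}). At the
finest level, this diffusivity is produced by a rapidly oscillating horizontal
shear flow (Section~\ref{sec:stirring}). Since the fingers are thin, a horizontal
flow of negligible energy suffices to stir them. The energy that is dissipated is
supplied by gravity.

\section{The main results}

\subsection{Bulk quantities and notations}
As in~\cite{KMW}, a bar denotes the average over $y$, and
$\dashint f=\int_\R\bar f\,dz$. We put $\|f\|^2=\dashint|f|^2$ and
$[\rho]=\rho_+-\rho_-$. The released potential energy, the kinetic energy, the
dissipated energy and the mixing entropy are
\begin{align}
E_p&=\frac{g}{[\rho]}\dashint(\rho_0-\rho)z,&
E_k&=\frac1{2[\rho]}\dashint\rho|\bu|^2,\\
E_d&=\frac{2\nu}{[\rho]}\int_0^t\dashint\rho|D\bu|^2\,dt',&
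H&=\frac1{[\rho]^2}\dashint(\rho_+-\rho)(\rho-\rho_-).
\end{align}
We also need the harmonic mean of the density and the flux function
\begin{equation}
\tilde\rho=\Bigl(\overline{\rho^{-1}}\Bigr)^{-1},\qquad
F(\bar\rho)=\frac{(\rho_+-\bar\rho)(\bar\rho-\rho_-)}{\rho_++\rho_--\bar\rho}.
\end{equation}
By~\cite[Lemma 3]{KMW}, $0\leqslant\bar\rho-\tilde\rho\leqslant F(\bar\rho)$, with
equality on the right only for unmixed fluids. We define the width $h(t)$, the
molecular mixing fraction $\theta(t)\in[0,1]$ and the dissipated fraction
$\delta(t)$ by
\begin{equation}\label{eq:defs}
E_p=\frac{gh^2}{6(1-A^2)},\quad
\int_\R(\bar\rho-\tilde\rho)\,dz=(1-\theta)\int_\R F(\bar\rho)\,dz,\quad
E_k=(1-\delta)E_p .
\end{equation}
For small $A$, $h$ is the half-width of the linear profile with energy $E_p$, and
$\theta$ is the usual mixing fraction of~\cite{Youngs1991}. By the energy balance
(Lemma~\ref{lem:balance}), $\delta E_p$ equals $E_d$ up to the initial energies,
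the diffusive term $g\kappa t$ and the work of $\ff$. The energy bound
of~\cite{KMW} reads $\limsup_{t\to\infty}h/(Agt^2)\leqslant1/2$.

\subsection{A bound that accounts for dissipation}

\begin{Theorem}\label{thm:bound}
Let $d\geqslant2$, $\kappa>0$ and $\nu\geqslant0$. Every classical solution
of~\eqref{eq:rho}-\eqref{eq:u} satisfies
\begin{equation}\label{eq:bound}
\sqrt{h(t)}\leqslant\bigl(h(0)^2+6\kappa t\bigr)^{1/4}
+\int_0^t\sqrt{\tfrac12(1-\theta)(1-\delta)Ag}\;dt'.
\end{equation}
\end{Theorem}

In particular, a self-similar limit with $h=\alpha Agt^2$ and constant $\theta$
and $\delta$ obeys
\begin{equation}\label{eq:slowdown}
\alpha\leqslant\tfrac12(1-\theta)(1-\delta).
\end{equation}

\subsection{Self-similar mixing layers}
Given $\delta_*\in(0,1)$, define $q\in(0,1)$ and a function $\phi$ on
$[\rho_-,\rho_+]$ by
\begin{equation}\label{eq:phi}
q=\frac{1-\delta_*}{1+\delta_*},\qquad
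\phi(r)=\frac{r^{2q}}{[\rho]}\int_{\rho_-}^{\rho_+}\frac{dr'}{(r')^{2q}}.
\end{equation}
The normalization means that $\int_{\rho_-}^{\rho_+}dr/\phi=[\rho]$. The
parametric formulas
\begin{equation}\label{eq:profile}
z=\frac{q\,gt^2}{2(1+q)}\bigl(\phi(r)-1\bigr),\qquad
\bar\rho^*=\rho_-+\int_{\rho_-}^r\frac{dr'}{\phi(r')},\qquad
r\in[\rho_-,\rho_+],
\end{equation}
define a profile $\bar\rho^*(z,t)$ on $\alpha_-Agt^2\leqslant
z\leqslant\alpha_+Agt^2$, where
\begin{equation}\label{eq:edges}
\alpha_\pm=\frac{q}{2(1+q)}\,\frac{\phi(\rho_\pm)-1}{A}.
\end{equation}
We extend it by $\rho_0$ outside this interval.

\begin{Theorem}\label{thm:main}
Let $d\geqslant3$, and fix $\rho_+>\rho_->0$, $g,L,T,\sigma>0$ and
$\delta_*\in(0,1)$. For all small $\kappa$ there is a classical solution
$(\rho^\kappa,\bu^\kappa)$ of~\eqref{eq:rho}-\eqref{eq:u} on $[0,T]$, with
$\nu=\sigma\kappa$ and a force $\ff^\kappa$, such that the following hold as
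$\kappa\to0$.
\begin{enumerate}
\item[(i)] The fluid is initially at rest. The initial density is a monotone
function of $z$ that equals $\rho_0$ outside an interval shrinking to a point. The
velocities are uniformly bounded, and
\begin{equation}
\int_0^T\|\ff^\kappa\|^2\,dt\to0.
\end{equation}
\item[(ii)] $\bar\rho^\kappa-\bar\rho^*\to0$ in $L^1(\R)$, uniformly in
$t\in[0,T]$.
\item[(iii)] There are constants $\alpha_*,H_*>0$ and $\theta_*\in(0,1)$,
depending only on $A$ and $\delta_*$, such that for every $t\in(0,T]$
\begin{gather}
h(t)\to\alpha_*Agt^2,\qquad \theta(t)\to\theta_*,\qquad\delta(t)\to\delta_*,\\
\frac{E_d(t)}{E_p(t)}\to\delta_*,\qquad
\frac{2\kappa}{[\rho]^2}\int_0^t\|\nabla\rho^\kappa\|^2\,dt'\to H_*Agt^2 .
\label{eq:anomaly}
\end{gather}
\end{enumerate}
For every $A$ we have $-\alpha_->\alpha_+$ if and only if $\delta_*>3/5$. As
$A\to0$, $\theta_*$ tends to $\theta_0=1-q$, and $\alpha_*$, $\alpha_+$ and
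$-\alpha_-$ all tend to
\begin{equation}\label{eq:grea}
\tfrac12(1-\theta_0)(1-\delta_*)=\frac{(1-\theta_0)^2}{2-\theta_0}.
\end{equation}
\end{Theorem}

\begin{Remark}
The limits~\eqref{eq:anomaly} say that viscous dissipation and molecular mixing
take place at all times, at rates that do not depend on $\kappa$ or $\sigma$.
Since $\theta_0$ ranges over $(0,1)$, the constant $1/2$ in~\eqref{eq:slowdown}
cannot be lowered on any interval of mixing fractions. The right-hand side
of~\eqref{eq:grea} appears in the physics literature: it is the case of purely
vertical structures in the rapid acceleration model of Gr\'ea~\cite{Grea}. Here it
is attained by limits of solutions of the full equations.
\end{Remark}

\begin{Remark}
Some perturbation is necessary, because the unforced evolution of our initial data
is pure diffusion. The work done by $\ff^\kappa$ tends to zero, while the
potential energy that is released and then dissipated is of order one. Thus the
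force only steers the instability. The restriction $d\geqslant3$ arises because we
stir the fingers in a second horizontal direction.
\end{Remark}

\subsection{Two-fluid flows}\label{sec:twofluid}
Theorem~\ref{thm:main} rests on a general approximation theorem. Consider two
fluids with volume fractions $s$ and $1-s$, densities $\rho_1,\rho_2$ and vertical
velocities
\begin{equation}
w_1=(1-s)U,\qquad w_2=-sU,
\end{equation}
all functions of $(z,t)$. Put $m_i=\rho_iw_i$ and
$D_i=\partial_t+w_i\partial_z$. If fluid $i$ entrains the other fluid at the rate
$\lambda_i$, the balances of volume and mass are
\begin{gather}
s_t+(sw_1)_z=s\lambda_1-(1-s)\lambda_2,\label{eq:T1}\\
D_1\rho_1=\lambda_1(\rho_2-\rho_1),\qquad
D_2\rho_2=\lambda_2(\rho_1-\rho_2).\label{eq:T2}
\end{gather}
The balance of momentum requires both of
\begin{equation}\label{eq:Gi}
G_1=D_1m_1+g\rho_1-\lambda_1(m_2-m_1),\qquad
G_2=D_2m_2+g\rho_2-\lambda_2(m_1-m_2)
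\end{equation}
to equal $-p_z$. We call $G=G_1-G_2$ the \emph{defect}. By~\eqref{eq:T2},
\begin{equation}\label{eq:G}
G=\rho_1D_1w_1-\rho_2D_2w_2+g(\rho_1-\rho_2)+(\lambda_1\rho_2+\lambda_2\rho_1)U .
\end{equation}
For a function $\Phi(\rho,w)$ we write
$\langle\Phi\rangle=s\Phi(\rho_1,w_1)+(1-s)\Phi(\rho_2,w_2)$.

A \emph{regular two-fluid flow} is a smooth solution
of~\eqref{eq:T1}-\eqref{eq:T2} on $\R\times[0,T]$ with $0<s<1$, $\lambda_i>0$ and
$\rho_-\leqslant\rho_i\leqslant\rho_+$ that is trivial outside a set
$\Omega=[-Z,Z]\times[t_0,T]$, $t_0>0$, in the following sense. Outside $\Omega$ we
have $U=0$ and $\rho_1=\rho_2=\rin(z)$. On each of the half-lines
$\pm z\geqslant Z$ we have $\rin=\rho_\pm$, and $s$ and $\lambda_i$ do not depend
on $z$.

\begin{Theorem}\label{thm:twofluid}
Let $d\geqslant3$ and $L,\sigma>0$, and let a regular two-fluid flow be given. For
all small $\kappa$ there is a classical solution of~\eqref{eq:rho}-\eqref{eq:u}
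with $\nu=\sigma\kappa$, initial data $(\rin,0)$ and $\bu^\kappa=0$ for
$|z|\geqslant Z+1$, such that as $\kappa\to0$
\begin{equation}
\int_0^T\|\ff^\kappa\|^2dt\to\int_0^T\!\!\int_\R s(1-s)G^2\,dz\,dt,
\end{equation}
$\sup|\bv^\kappa|\to0$ and $\limsup\sup|w^\kappa|\leqslant\sup|U|$. Moreover, for
every locally Lipschitz function $\Phi$ on $(0,\infty)\times\R$,
\begin{equation}\label{eq:young}
\sup_{t\leqslant T}\int_\R
\bigl|\,\overline{\Phi(\rho^\kappa,w^\kappa)}-\langle\Phi\rangle\bigr|\,dz\to0 .
\end{equation}
\end{Theorem}

\begin{Remark}
The entrainment rates are arbitrary. Hence the equations of motion, up to
vanishing forces, do not single out any closure for them.
\end{Remark}

\section{The self-similar layers and some comparisons}\label{sec:layers}

\subsection{Connection with scalar conservation laws}
We now solve the two-fluid equations with $G=0$. Let
\begin{equation}
c(t)=\frac{q\,gt}{1+q},\qquad N(r)=\frac r{\phi(r)},
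\end{equation}
and define $r(z,t)$ in the mixing zone by $\phi(r)=1+2z/(ct)$, as
in~\eqref{eq:profile}. In this subsection $\bar\rho$ stands for $\bar\rho^*$, and a
prime denotes $d/dr$. Consider the polynomial
\begin{equation}
Q(\zeta)=\zeta(\zeta-\bar\rho)-N(\zeta-r).
\end{equation}

\begin{Lemma}[The self-similar layer]\label{lem:layer}
The roots $\rho_1<\rho_2$ of $Q$ are smooth, strictly increasing functions from
$[\rho_-,\rho_+]$ to itself, with $\rho_1(\rho_-)=\rho_-$ and
$\rho_2(\rho_+)=\rho_+$. Put
\begin{equation}\label{eq:layer}
s=\frac{\rho_2-\bar\rho}{\rho_2-\rho_1},\qquad
U=\frac{c(\rho_2-\rho_1)}N,\qquad
\lambda_1=\lambda_2=\frac{\Lambda s(1-s)}t,
\end{equation}
where $\Lambda=2(1-q)/q$. Then $s=1$ at the lower edge, $s=0$ at the upper edge,
and $0<s<1$ in between. In the mixing zone \eqref{eq:T1}-\eqref{eq:T2} hold with
$G=0$, and
\begin{gather}
\langle\rho\rangle=\bar\rho,\quad\langle\rho^{-1}\rangle=\frac1r,\quad
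\langle\rho w\rangle=-c(\bar\rho-r),\quad
\langle\rho w^2\rangle=c^2(\bar\rho-r),\label{eq:moments}\\
(1-2s)U-\frac{2z}t=s(1-s)\frac{(\rho_2-\rho_1)U}N.\label{eq:sonic}
\end{gather}
\end{Lemma}

\begin{proof}
Since $\bar\rho'=1/\phi$ is decreasing, $\bar\rho-r$ is strictly concave in $r$.
It vanishes at $\rho_\pm$, so it is positive in between. Therefore
\[
Q(r)=r(r-\bar\rho),\qquad Q(\bar\rho)=Q(N)=N(r-\bar\rho)
\]
are negative in the interior, and $r$, $\bar\rho$ and $N$ lie strictly between the
roots. At the endpoints $Q=(\zeta-r)(\zeta-N)$. As $\phi(\rho_-)<1<\phi(\rho_+)$,
the roots are distinct there too, with $\rho_1=\rho_-$ at the lower edge and
$\rho_2=\rho_+$ at the upper edge. This proves the claims on smoothness and on
$s$. Write $\rho_{21}=\rho_2-\rho_1$. From $N'=(1-2q)/\phi$ we get
$\partial_rQ=-2(1-q)(\zeta-r)/\phi$, and hence
\begin{equation}\label{eq:roots}
\rho_1'=\frac{2(1-q)}\phi\,\frac{r-\rho_1}{\rho_{21}},\qquad
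\rho_2'=\frac{2(1-q)}\phi\,\frac{\rho_2-r}{\rho_{21}} .
\end{equation}
Both are positive in the interior.

The relations $\rho_1+\rho_2=\bar\rho+N$ and $\rho_1\rho_2=Nr$ give
$\langle\rho^{-1}\rangle=1/r$. Thus the numbers $c(r/\rho_i-1)$ have mean zero,
and their difference is $U$. They must be $w_1$ and $w_2$, so that
\begin{equation}\label{eq:mi}
m_i=c(r-\rho_i).
\end{equation}
This gives~\eqref{eq:moments}. Also
$w_1+w_2-2z/t=c(\bar\rho/N-\phi)=c(\bar\rho-r)/N$, and
$c(\bar\rho-r)=-\langle\rho w\rangle=s(1-s)\rho_{21}U$. This
gives~\eqref{eq:sonic}.

Next, $D_i\phi=\frac2t(r/\rho_i-\phi)$ and $\phi'=2q\phi/r$, so that
\begin{equation}\label{eq:Dr}
D_ir=\frac r{qt}\,\frac{N-\rho_i}{\rho_i}.
\end{equation}
We have $N-\rho_1=s\rho_{21}$ and
$r-\rho_1=\rho_1w_1/c=(1-s)\rho_1\rho_{21}/N$. Similarly
$\rho_2-N=(1-s)\rho_{21}$ and $\rho_2-r=s\rho_2\rho_{21}/N$. Inserting these
in~\eqref{eq:roots} and~\eqref{eq:Dr} yields~\eqref{eq:T2} with the
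rates~\eqref{eq:layer}. Differentiation of~\eqref{eq:profile} gives
\begin{equation}\label{eq:law}
\bar\rho_t=c\,(\bar\rho-r)_z=-\langle\rho w\rangle_z .
\end{equation}
On the other hand,
\[
\langle\rho\rangle_t+\langle\rho w\rangle_z
=sD_1\rho_1+(1-s)D_2\rho_2-\rho_{21}\bigl(s_t+(sw_1)_z\bigr),
\]
so~\eqref{eq:T1} follows from~\eqref{eq:T2}. Finally, \eqref{eq:T2}
and~\eqref{eq:mi} give $G_i=\dot c(r-\rho_i)+cD_ir+g\rho_i$. By~\eqref{eq:Dr},
\[
G=\rho_{21}\Bigl(\frac c{qt}+\dot c-g\Bigr)=0.\qedhere
\]
\end{proof}

Define the concave function $F_q$ by $F_q(\bar\rho)=\bar\rho-r$.
By~\eqref{eq:law}, the profile $\bar\rho^*$ is the rarefaction wave of the
conservation law $\bar\rho_t=c(t)F_q(\bar\rho)_z$. For $q=1$ there is no
entrainment and $F_q=F$. We then recover the extremal profile of~\cite{KMW}, with
$\alpha_\pm=\pm1/(2(1\mp A))$; see~\cite{GK} for the factor $1/2$. As $q$
decreases, molecular mixing changes both the size and the shape of the flux.

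\subsection{Comparison with weak solutions and with forced flows}
Gebhard and Kolumb\'an~\cite{GK} construct weak solutions of the immiscible Euler
equations with $h=\lambda Agt^2$ for each $\lambda\in(0,1/2)$. These dissipate the
fraction $1-2\lambda$ of the released energy, up to an arbitrarily small error.
They therefore saturate~\eqref{eq:slowdown} with $\theta=0$. Their profile has the
shape corresponding to $q=1$ for all $\lambda$, so their bubbles are always the
faster. Theorem~\ref{thm:main} concerns $\theta>0$ and classical solutions at a
fixed Schmidt number.

Anomalous dissipation for the forced Navier-Stokes equations was obtained by Bru\`e
and De Lellis~\cite{BD}. We borrow from them the idea of dissipating the vertical
velocity by horizontal stirring. Their forces are bounded in H\"older spaces,
which we do not claim, but converge to a non-zero limit, and their dissipation
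occurs at a single time. The idea that forces small in $L^2$ can steer an ideal
fluid is due to Shnirelman~\cite{Shnirelman}. Our stirring is the classical
dispersion by an oscillating shear flow~\cite{Taylor1953,YRG}. Shear flows at
separated scales were used to produce anomalous diffusion of a passive scalar
in~\cite{AV}.

\subsection{Comparison with the experimental data}
The simulations in~\cite{Dimonte2004} give roughly $\theta=0.8$ and $\delta=0.5$.
With these values, \eqref{eq:slowdown} lowers the bound on $\alpha$ from $0.5$ to
about $0.05$. This accounts for the order of magnitude missing in~\cite{KMW}.

Table~\ref{tab} lists the constants~\eqref{eq:edges} for $\delta_*=2/3$, which
corresponds to $\theta_0=0.8$. The observed values are those collected
in~\cite{KMW} from~\cite{Banerjee2020}. The layers have the observed order of
magnitude, and their spikes are faster than their bubbles. Their bubble constant
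also stays bounded as $A\to1$. Indeed, for $q<1/2$ it tends to
$q^2/((1+q)(1-2q))$. A similar asymmetry is found in~\cite{GB} from a turbulent
diffusivity model. We do not claim quantitative agreement: our flows consist of
ordered fingers, and the observed dissipated fraction lies below our threshold
$3/5$.

\begin{table}[ht]
\centering
\begin{tabular}{||c||c|c|c||c|c|c||}\hline
 & \multicolumn{3}{c||}{$\alpha_+$} & \multicolumn{3}{c||}{$-\alpha_-$}\\
$A$ & $\delta_*=0$ & $\delta_*=2/3$ & Observed
    & $\delta_*=0$ & $\delta_*=2/3$ & Observed\\ \hline
$0.2$  & $0.63$ & $0.033$ & $0.055$ & $0.42$ & $0.034$ & $0.05$\\
$0.6$  & $1.25$ & $0.035$ & $0.06$  & $0.31$ & $0.039$ & $0.09$\\
$0.8$  & $2.5$  & $0.039$ & $0.05$  & $0.28$ & $0.045$ & $0.11$\\
$0.97$ & $16.7$ & $0.048$ & $0.05$  & $0.25$ & $0.061$ & $0.14$\\ \hline
\end{tabular}
\caption{The edges of the mixing zone without and with dissipation.}
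\label{tab}
\end{table}

\section{Differential inequalities on energy and entropy}
The results of this section follow~\cite[Sections 4 and 5]{KMW}.

\begin{Lemma}[Balance laws]\label{lem:balance}
A classical solution satisfies
\begin{gather}
\dot E_p=g\kappa-\frac g{[\rho]}\dashint\rho w,\qquad
\dot H=\frac{2\kappa}{[\rho]^2}\|\nabla\rho\|^2,\label{eq:Ep}\\
\dot E_k+\dot E_d=\dot E_p-g\kappa+\frac1{[\rho]}\dashint\ff\cdot\bu.
\label{eq:Ek}
\end{gather}
\end{Lemma}

\begin{proof}
For~\eqref{eq:Ep}, multiply~\eqref{eq:rho} by $z$ and by $\rho_++\rho_--2\rho$,
and integrate by parts. For~\eqref{eq:Ek}, add $|\bu|^2/2$ times~\eqref{eq:rho} to
the scalar product of~\eqref{eq:u} with $\bu$. The two terms that contain $\kappa$
combine into the divergence of $\kappa|\bu|^2\nabla\rho/2$.
\end{proof}

\begin{Lemma}[Growth of the width]\label{lem:h}
A classical solution satisfies
\begin{equation}
\dot h\leqslant\frac{3\kappa}h+\sqrt{2(1-\theta)(1-\delta)Agh}.
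\end{equation}
\end{Lemma}

\begin{proof}
Incompressibility gives $\bar w=0$, and
$\overline{(\rho-\tilde\rho)^2/\rho}=\bar\rho-\tilde\rho$. By the Cauchy-Schwarz
inequality,
\begin{equation}\label{eq:CS}
-\dashint\rho w=\dashint(\tilde\rho-\rho)w
\leqslant\Bigl(\int_\R(\bar\rho-\tilde\rho)\,dz\Bigr)^{1/2}
\bigl(2[\rho]E_k\bigr)^{1/2}.
\end{equation}
The interpolation inequality~\cite[Theorem 3]{KMW} states that every profile
$\bar\rho$ with values in $[\rho_-,\rho_+]$ satisfies
\begin{equation}\label{eq:interp}
\Bigl(\int_\R F(\bar\rho)\,dz\Bigr)^2
\leqslant2\int_{\rho_-}^{\rho_+}F'(r)^2\,dr\int_\R(\rho_0-\bar\rho)z\,dz .
\end{equation}
Since $\int F'^2=[\rho]^3/(3\rho_+\rho_-)$, this means that
$\int F(\bar\rho)\,dz\leqslant2[\rho]Ah/(3(1-A^2))$. We insert this
and~\eqref{eq:defs} in~\eqref{eq:Ep} and~\eqref{eq:CS} and obtain
\[
\frac{h\dot h}{3(1-A^2)}\leqslant\kappa
+\frac{h\sqrt{2(1-\theta)(1-\delta)Agh}}{3(1-A^2)}.\qedhere
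\]
\end{proof}

\begin{Remark}
For the layers of Lemma~\ref{lem:layer}, \eqref{eq:CS} is an equality
by~\eqref{eq:moments}. The inequality~\eqref{eq:interp} also holds with $F_q$ in
place of $F$, and it is then an equality because $\bar\rho^*$ is the rarefaction
wave of $F_q$. In this sense the layers are extremal for every $A$.
\end{Remark}

\section{Approximation of two-fluid flows}
Throughout this section a regular two-fluid flow is fixed, and constants may
depend on it.

\subsection{From two fluids to fingers}\label{sec:fingers}
Let $Y\in\R/2\mathbb Z$ be a rescaled horizontal variable. For functions of $Y$,
the bar and the norm $\|\cdot\|$ refer to the average over $Y$. A \emph{finger
flow} consists of smooth functions $R,V,W,K$ of $(Y,z,t)$ and $P$ of $(z,t)$, with
$K>0$ and $\rho_-\leqslant R\leqslant\rho_+$, such that
\begin{equation}\label{eq:finger}
V_Y+W_z=0,\qquad\cL R=0,\qquad\text{where }
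\cL=\partial_t+V\partial_Y+W\partial_z-\partial_YK\partial_Y .
\end{equation}
Its defect is
\begin{equation}
\Gamma=\cL(RW)+gR+P_z .
\end{equation}
We require that $V=W=\Gamma=0$ and $R=\rin$ for $(z,t)\notin\Omega$. We shall use
the identity
\begin{equation}\label{eq:product}
\cL(ab)=a\cL b+b\cL a-2Ka_Yb_Y .
\end{equation}

\begin{Lemma}[Fingers]\label{lem:fingers}
For small $\eps>0$ there is a finger flow with $|W|\leqslant|U|+C\eps$ such that,
as $\eps\to0$,
\[
\int_0^T\|\Gamma\|^2dt\to\int_0^T\!\!\int_\R s(1-s)G^2\,dz\,dt,
\]
and $(R,W)$ converges in $\|\cdot\|$, uniformly in $t$, to the pair that equals
$(\rho_1,w_1)$ for $|Y|<s$ and $(\rho_2,w_2)$ for $s<|Y|<1$.
\end{Lemma}

\begin{proof}
All functions below are even in $Y$, except $V$ and $I$, which are odd. We work on
$0\leqslant Y\leqslant1$. We call $\{|Y-s|\leqslant\eps\}$ the transition layer.
The symbol $\cO$ denotes any function that is bounded by $C$ in this layer and by
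$C\eps$ outside it.

\emph{Step 1. The velocity.} Let $\varphi$ be smooth and nondecreasing, with
$\varphi=0$ on $(-\infty,-1]$ and $\varphi=1$ on $[1,\infty)$. Put
\[
\chi=\varphi\Bigl(\frac{s-Y}\eps\Bigr),\qquad X=\chi+\eps\cos\pi Y .
\]
Then $X=\mathbf 1_{Y<s}+\cO$. Also $X_Y<0$ on $(0,1)$, $|X_Y|\leqslant C/\eps$,
and $X_Y=O(\eps)$ outside the layer. Define
\[
R^\eps=\rho_1X+\rho_2(1-X),\qquad M=m_1X+m_2(1-X)-m_0,
\]
\[
W=\frac M{R^\eps},\qquad V=-\int_0^YW_z\,dY',
\]
where $m_0(z,t)$ is determined by $\int_0^1W\,dY=0$. Then $V$ is periodic.

Let $\partial$ be $\partial_t$ or $\partial_z$. We have
$\partial X=-(\partial s)X_Y+O(\eps)$. Hence, if $\Phi(X,z,t)$, $\Phi_X$,
$\partial\Phi$ and $\partial\Phi_X$ are bounded uniformly in $\eps$, then
\begin{equation}\label{eq:star}
\partial\int_0^Y\Phi(X)\,dY'=\int_0^Y(\partial\Phi)(\mathbf 1_{Y'<s})\,dY'
+(\partial s)\bigl(\Phi(1)-\Phi(X(Y))\bigr)+O(\eps).
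\end{equation}
For $Y=1$, the right-hand side is $\partial(s\Phi(1)+(1-s)\Phi(0))+O(\eps)$. Apply
this to $(M+m_0)/R^\eps$ and to $1/R^\eps$. Since $sw_1+(1-s)w_2=0$, we find that
$m_0$ and its first derivatives are $O(\eps)$. In particular
$|W|\leqslant|U|+C\eps$. Next, \eqref{eq:star} applied to $W$ shows that $V$ is
bounded and that
\[
V=-(sw_1)_z+Ws_z+O(\eps)\quad\text{in the layer}.
\]
Let $J=s\lambda_1-(1-s)\lambda_2$. By~\eqref{eq:T1},
\begin{equation}\label{eq:DX}
X_t+VX_Y+WX_z=(V-s_t-Ws_z)X_Y+O(\eps)=-JX_Y+\cO .
\end{equation}

\emph{Step 2. The diffusivity.} Define
\[
I=\lambda_1Y\chi+\lambda_2(1-Y)(1-\chi),\qquad K=-I/X_Y .
\]
Near $Y=0$ we have $K=\lambda_1Y/(\eps\pi\sin\pi Y)$, and similarly near $Y=1$.
Thus $K$ extends to a smooth, positive, even, periodic function. Since
$c_0\min(Y,1-Y)\leqslant I\leqslant C$ for some $c_0>0$,
\begin{equation}\label{eq:K}
KX_Y^2\leqslant C|X_Y|\leqslant\frac C\eps,\qquad\int_0^1\frac{dY}K\leqslant C .
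\end{equation}
In the layer $\lambda_1Y-\lambda_2(1-Y)=J+O(\eps)$. Therefore
\[
-(KX_Y)_Y=I_Y=\lambda_1X-\lambda_2(1-X)+JX_Y+\cO .
\]
The singular term cancels the one in~\eqref{eq:DX}, and
$\cL X=\lambda_1X-\lambda_2(1-X)+\cO$. Note also that $X(W-w_1)$ and
$(1-X)(W-w_2)$ are $\cO$. It follows that for smooth functions $a_i(z,t)$
\begin{multline*}
\cL\bigl(a_1X+a_2(1-X)\bigr)=X\bigl(D_1a_1-\lambda_1(a_2-a_1)\bigr)\\
+(1-X)\bigl(D_2a_2-\lambda_2(a_1-a_2)\bigr)+\cO .
\end{multline*}
Take $a_i=\rho_i$ and $a_i=m_i$, and define $P$ by $P_z=-sG_1-(1-s)G_2$.
By~\eqref{eq:T2} and~\eqref{eq:Gi},
\begin{equation}\label{eq:approx}
\cL R^\eps=\cO,\qquad\cL M+gR^\eps+P_z=(X-s)G+\cO .
\end{equation}
Both left-hand sides vanish outside $\Omega$.

\emph{Step 3. The exact density.} Let $R$ solve $\cL R=0$ with initial data
$\rin$. The coefficients and $\sqrt K$ are smooth with bounded derivatives. The
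representation of $R$ by the associated stochastic flow~\cite{Kunita} shows that
$R$ is smooth, takes values in $[\rho_-,\rho_+]$, and equals $\rin$ outside
$\Omega$. The error $e=R-R^\eps$ vanishes outside $\Omega$ and solves $\cL e=\cO$.
By the second bound in~\eqref{eq:K},
\[
\sup_Ye^2\leqslant C\int_0^1(e^2+Ke_Y^2)\,dY .
\]
Since $\int_0^1|\cO|\,dY\leqslant C\eps$, the energy estimate reads
\[
\frac12\frac d{dt}\|e\|^2+\|\sqrt Ke_Y\|^2
\leqslant C\eps\int_{-Z}^Z\sup_Y|e|\,dz
\leqslant C\eps\bigl(\|e\|+\|\sqrt Ke_Y\|\bigr).
\]
Gronwall's inequality gives
\begin{equation}\label{eq:e}
\sup_t\|e\|^2+\int_0^T\|\sqrt Ke_Y\|^2dt
+\int_0^T\!\!\int_\R\sup_Ye^2\,dz\,dt\leqslant C\eps^2 .
\end{equation}
This proves the convergence of $(R,W)$.

\emph{Step 4. The defect.} We have $RW=M+eW$. By~\eqref{eq:product}
and~\eqref{eq:approx},
\[
\Gamma=(X-s)G+\cO+ge+e\,\cL W-2Ke_YW_Y .
\]
Now $|R^\eps_Y|+|W_Y|\leqslant C|X_Y|$, so $KW_Y^2\leqslant C/\eps$
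by~\eqref{eq:K}. Applying~\eqref{eq:product} to $M=R^\eps W$ gives
$|\cL W|\leqslant C(1+|X_Y|)$, and hence $\int_0^1(\cL W)^2dY\leqslant C/\eps$.
By~\eqref{eq:e}, each of the last four terms in $\Gamma$ has squared space-time
norm at most $C\eps$. Finally, $\overline{(X-s)^2}=s(1-s)+O(\eps)$.
\end{proof}

\subsection{From fingers to classical solutions}\label{sec:stirring}
We now replace the diffusivity $K$ by a horizontal shear flow that oscillates in
$y_2$ and in time. In general such a flow transports mass and momentum at
different rates. Its frequency is chosen below to make the two rates equal.

\begin{Lemma}[Stirring]\label{lem:stirring}
Let a finger flow and $\sigma>0$ be given. For all small $\kappa$ there are a
number $\ell\in\{L/2,L/4,L/6,\dots\}$ and a classical solution
of~\eqref{eq:rho}-\eqref{eq:u} with $\nu=\sigma\kappa$, initial data $(\rin,0)$
and $\bu=0$ for $|z|\geqslant Z+1$, such that, with $Y=y_1/\ell$,
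\begin{equation}
\sup\bigl(|\bv|+|w-W|\bigr)+\sup_t\dashint|\rho-R|
+\Bigl(\int_0^T\|\ff-\Gamma\mathbf e_z\|^2dt\Bigr)^{1/2}
\leqslant C\kappa^{1/10}.
\end{equation}
Here $C$ depends on the finger flow, $\sigma$ and $L$, but not on $\kappa$.
\end{Lemma}

\begin{proof}
We may assume that $d=3$, since the solution can be taken independent of any
further variables. Choose $k\in(2\pi/L)\mathbb N$ comparable to $\kappa^{-3/5}$
and $\ell$ comparable to $\kappa^{2/5}$. Put
\[
n=k\sqrt\kappa,\qquad\omega=ky_2-\sqrt\sigma\,n^2t .
\]
Then $n\sim\kappa^{-1/10}$, $\ell\sim n^{-4}$, $k\sim n^6$ and
$\sqrt\kappa/\ell\sim1/n$. We denote the average over $\omega$ by
$\{\cdot\}$. All error terms $O(\cdot)$ below are uniform and supported in
$|z|\leqslant Z+1$.

\emph{Step 1. The ansatz.} Let $b$ be the product of $\sqrt{2(1+\sigma)K}$ with a
smooth function of $(z,t)$ that equals $1$ on $\Omega$ and vanishes for
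$|z|\geqslant Z+1$ and near $t=0$. Since $R_Y=W_Y=0$ outside $\Omega$, the cutoff
does not affect $bR_Y$ or $bW_Y$. We set
\begin{gather*}
\rho^a=R+\frac{R_1}n+\frac{R_2}{n^2},\qquad w=W+\frac{W_1}n+\frac{W_2}{n^2},\\
v_1=\ell\,(V+nb\cos\omega),\qquad
v_2=-\frac1k\bigl(nb_Y\sin\omega+\partial_\omega^{-1}\partial_z(w-W)\bigr).
\end{gather*}
The correctors $R_j,W_j$ are trigonometric polynomials in $\omega$ with mean zero.
Their coefficients are smooth functions of $(Y,z,t)$ that do not depend on
$\kappa$ and vanish outside $\Omega$. The field $\bu=(v_1,v_2,w)$ is periodic and
divergence free, and it vanishes at $t=0$.

For $\mu\in\{1,\sigma\}$ and a smooth function $\Phi(Y,\omega,z,t)$ that is
constant for $z\geqslant Z+1$ and for $z\leqslant-Z-1$,
\begin{multline}\label{eq:expand}
(\partial_t+\bu\cdot\nabla-\mu\kappa\Delta)\Phi
=n^2\mathcal A_\mu\Phi+n\mathcal B\Phi\\
+(\partial_t+V\partial_Y+W\partial_z)\Phi+O(1/n).
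\end{multline}
On the right $\partial_t$ is taken at fixed $\omega$, and
\[
\mathcal A_\mu=-\sqrt\sigma\,\partial_\omega-\mu\partial_\omega^2,\qquad
\mathcal B\Phi=\partial_Y(b\cos\omega\,\Phi)
-\partial_\omega(b_Y\sin\omega\,\Phi).
\]
The operator $\mathcal A_\mu$ is invertible on trigonometric polynomials with mean
zero.

\emph{Step 2. The correctors.} We take
\[
R_1=-\frac{bR_Y}{1+\sigma}\bigl(\cos\omega-\sigma^{1/2}\sin\omega\bigr),\qquad
W_1=-\frac{bW_Y}{1+\sigma}\bigl(\cos\omega-\sigma^{-1/2}\sin\omega\bigr).
\]
Then $\mathcal A_1R_1+\mathcal BR=0$ and $\mathcal A_\sigma W_1+\mathcal BW=0$.
Thus the terms of order $n$ cancel when~\eqref{eq:expand} is applied to $\rho^a$
and to $w$. Moreover,
\begin{gather*}
\{\mathcal BR_1\}=-(KR_Y)_Y,\qquad\{\mathcal BW_1\}=-(KW_Y)_Y,\\
\{\Pi\}=2KR_YW_Y,\qquad\text{where }
\Pi=(1+\sigma)\,\partial_\omega R_1\,\partial_\omega W_1 .
\end{gather*}
Choose $R_2$ and $W_2$ so that $\mathcal A_1R_2+\mathcal BR_1$ and
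$\mathcal A_\sigma W_2+\mathcal BW_1-\Pi/R$ do not depend on $\omega$. Then
\begin{align}
(\partial_t+\bu\cdot\nabla-\kappa\Delta)\rho^a&=\cL R+O(1/n)=O(1/n),
\label{eq:resrho}\\
(\partial_t+\bu\cdot\nabla-\nu\Delta)w
&=\cL W+\frac{\Pi-2KR_YW_Y}R+O(1/n).\label{eq:resw}
\end{align}
The horizontal velocity and its derivatives in $(Y,\omega,z,t)$ are $O(n^{-3})$.
Hence
\begin{equation}\label{eq:resv}
(\partial_t+\bu\cdot\nabla-\nu\Delta)\bv=O(1/n),\qquad
\sqrt\kappa\,\nabla\bv=O(n^{-2}).
\end{equation}
The quantities $\sqrt\kappa\nabla\rho^a$, $\sqrt\kappa\nabla w$,
$\partial_z\rho^a$ and $\partial_z\bu$ are bounded, and
\begin{equation}\label{eq:cross}
(\kappa+\nu)\nabla\rho^a\cdot\nabla w=\Pi+O(1/n).
\end{equation}

\emph{Step 3. The force.} Take $p=P(z,t)$. For a density $\varrho$, let
$\ff[\varrho]$ be the force for which~\eqref{eq:u} holds. In components,
\begin{multline*}
f_i[\varrho]=\varrho\,(\partial_t+\bu\cdot\nabla-\nu\Delta)u_i
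-(\kappa+\nu)\nabla\varrho\cdot\nabla u_i\\
-\nu\nabla\varrho\cdot\partial_i\bu+(P_z+g\varrho)(\mathbf e_z)_i .
\end{multline*}
By the bounds in Step 2, $\nu\nabla\rho^a\cdot\partial_i\bu=O(n^{-2})$ for each
$i$. By~\eqref{eq:resv}, the horizontal components of $\ff[\rho^a]$ are $O(1/n)$.
By~\eqref{eq:resw}, \eqref{eq:cross} and~\eqref{eq:product}, the vertical
component is
\[
R\,\cL W-2KR_YW_Y+P_z+gR+O(1/n)=\Gamma+O(1/n).
\]

Now let $\rho$ be the solution of the linear equation~\eqref{eq:rho} with the
velocity $\bu$ and the initial data $\rin=\rho^a|_{t=0}$. It is smooth and takes
values in $[\rho_-,\rho_+]$, and $\rho-\rho_0$ has Gaussian decay. Put
$\ff=\ff[\rho]$ and $e=\rho-\rho^a$. By~\eqref{eq:resrho}, $L^1$-contraction and
the energy estimate,
\[
\sup_t\Bigl(\dashint|e|+\|e\|\Bigr)
+\Bigl(\kappa\int_0^T\|\nabla e\|^2dt\Bigr)^{1/2}\leqslant\frac Cn .
\]
Both $(\partial_t+\bu\cdot\nabla-\nu\Delta)\bu$ and $\sqrt\kappa\nabla\bu$ are
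bounded. Hence $|\ff[\rho]-\ff[\rho^a]|\leqslant C(|e|+\sqrt\kappa|\nabla e|)$,
and the lemma follows.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem~\ref{thm:bound}}
Let $\beta=(\frac12(1-\theta)(1-\delta)Ag)^{1/2}$. By Lemma~\ref{lem:h}, the
function $a=\sqrt h$ satisfies $\dot a\leqslant3\kappa/(2a^3)+\beta$. The function
$a_0=(h(0)^2+6\kappa t)^{1/4}$ solves $\dot a_0=3\kappa/(2a_0^3)$. Therefore
$a_0+\int_0^t\beta\,dt'$ is a supersolution with the same initial value,
and~\eqref{eq:bound} follows by comparison.\qed

\subsection{Proof of Theorem~\ref{thm:twofluid}}
For each large integer $j$, take the finger flow of Lemma~\ref{lem:fingers} with
$\eps=1/j$. Choose $\kappa_j$ decreasing to zero so that the error in
Lemma~\ref{lem:stirring} for this flow is at most $1/j$ whenever
$\kappa\leqslant\kappa_j$. For $\kappa_{j+1}<\kappa\leqslant\kappa_j$ we use the
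solution built on the $j$-th finger flow. Since $2\ell$ divides $L$, the average
over $y$ of a function of $Y$ is its average over $Y$. All assertions now follow
from the two lemmas. For~\eqref{eq:young} we use that $(R,W)$ differs from its
limit only for $|z|\leqslant Z$, so that it also converges in $L^1$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
The layer of Lemma~\ref{lem:layer} is singular at its edges and at $t=0$. We first
approximate it by regular two-fluid flows. From now on its fields carry a star,
and $\langle\Phi\rangle^*=\Phi(\rho_0,0)$ outside the mixing zone.

\begin{Lemma}[Regularization]\label{lem:reg}
For small $\eta>0$ there is a regular two-fluid flow, with $Z$ and $\sup|U|$
bounded independently of $\eta$, such that $\rin$ is monotone and equals $\rho_0$
for $|z|\geqslant\eta^2$. As $\eta\to0$,
\[
\int_0^T\!\!\int_\R s(1-s)G^2\,dz\,dt\to0,\qquad
\sup_t\int_\R|\langle\Phi\rangle-\langle\Phi\rangle^*|\,dz\to0
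\]
for every locally Lipschitz $\Phi$.
\end{Lemma}

\begin{proof}
Constants in this proof do not depend on $\eta$. The functions $s^*$, $\rho_i^*$
and $\hat U=U^*/t$ are smooth functions of $\xi=z/t^2$ on the closed interval
$[\xi_-,\xi_+]$, $\xi_\pm=\alpha_\pm Ag$. A prime now denotes $d/d\xi$. Extend
$s^*$ by $1$ on the left and by $0$ on the right, and extend $\hat U$ to a smooth
function with compact support. Extend $\rho_i^*$ to Lipschitz functions with
values in $[\rho_-,\rho_+]$ that equal $\rho_0$ for large $|\xi|$, with
$\rho_1^*=\rho_-$ for $\xi\leqslant\xi_-$ and $\rho_2^*=\rho_+$ for
$\xi\geqslant\xi_+$.

\emph{Step 1. The edges.} Let $\Psi$ be smooth, with
$0\leqslant\Psi'\leqslant C$. We require that $\Psi$ is the identity on
$[3\eta,1-3\eta]$, equals $2\eta$ on $[0,\eta]$, and equals $1-2\eta$ on
$[1-\eta,1]$. Then $s=\Psi(s^*)$ is a smooth function of $\xi$. It satisfies
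$|s'|\leqslant C$, $|s-s^*|\leqslant2\eta$ and $s(1-s)\geqslant\eta$. Put
\[
j=\bigl((1-2s)\hat U-2\xi\bigr)s'+s(1-s)\hat U' .
\]
By~\eqref{eq:sonic}, $|(1-2s^*)\hat U-2\xi|\leqslant Cs^*(1-s^*)$ on
$[\xi_-,\xi_+]$, and $s'=0$ elsewhere. Hence $|j|\leqslant C_0s(1-s)$.

Let $\psi(\xi)\in[0,1]$ be smooth, equal to $1$ where $s^*\in[5\eta,1-5\eta]$ and
equal to $0$ where $s^*\notin(4\eta,1-4\eta)$. Define
\begin{align*}
\hat\lambda_1&=\psi\Lambda s(1-s)+(1-\psi)\,C_0(1-s),\\
\hat\lambda_2&=\psi\Lambda s(1-s)+(1-\psi)\Bigl(C_0s-\frac j{1-s}\Bigr).
\end{align*}
Then $0\leqslant\hat\lambda_1\leqslant C(1-s)$ and
$0\leqslant\hat\lambda_2\leqslant Cs$. Where $\psi>0$, equation~\eqref{eq:T1} for
the layer says that $j=\Lambda s(1-s)(2s-1)$. Therefore
$s\hat\lambda_1-(1-s)\hat\lambda_2=j$ everywhere.

\emph{Step 2. The initial time.} Let $\tau(t)$ be smooth and nondecreasing, with
$\tau=\eta$ for $t\leqslant\eta/2$, $\tau=t$ for $t\geqslant2\eta$, and
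$\dot\tau+\tau|\ddot\tau|\leqslant C$. From now on $\xi=z/\tau^2$. We set
$s=s(\xi)$ and
\[
U=\tau\dot\tau\,\hat U(\xi),\qquad
\lambda_1=\frac{\dot\tau}\tau\hat\lambda_1(\xi)+\eta(1-s),\qquad
\lambda_2=\frac{\dot\tau}\tau\hat\lambda_2(\xi)+\eta s .
\]
Both sides of~\eqref{eq:T1} equal $j\dot\tau/\tau$. Let $\rho_1,\rho_2$ solve the
linear system~\eqref{eq:T2} with $\rho_1=\rho_2=\rin$ at $t=0$, where $\rin$ is
any smooth function as in the statement. They are smooth, and they take values in
$[\rho_-,\rho_+]$ because $\lambda_i>0$. We have obtained a regular two-fluid flow
with $t_0=\eta/2$.

\emph{Step 3. The densities.} Let $\gamma_1,\gamma_2$ be the residuals of
$\rho_1^*(\xi),\rho_2^*(\xi)$ in~\eqref{eq:T2}. They are bounded by $C/\tau$ and
supported in $|\xi|\leqslant C$. Where $\psi=1$ they are $O(\eta)$, since a change
of time preserves~\eqref{eq:T2}. For $\xi>\xi_+$ we have $s=2\eta$ and
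$|\gamma_2|\leqslant[\rho]\lambda_2\leqslant C\eta/\tau$. For $\xi<\xi_-$ the same
holds with the two fluids interchanged. The measure of the set of
$\xi\in[\xi_-,\xi_+]$ with $\psi\neq1$ tends to zero. Since $dz=\tau^2d\xi$,
\[
\sup_t\int_\R\bigl(s\gamma_1^2+(1-s)\gamma_2^2\bigr)\,dz\to0 .
\]
By~\eqref{eq:T1}, the errors $e_i=\rho_i-\rho_i^*(\xi)$ satisfy
\begin{multline*}
\frac d{dt}\int_\R\bigl(se_1^2+(1-s)e_2^2\bigr)dz
=-\int_\R\bigl(s\lambda_1+(1-s)\lambda_2\bigr)(e_1-e_2)^2dz\\
-2\int_\R\bigl(se_1\gamma_1+(1-s)e_2\gamma_2\bigr)dz .
\end{multline*}
At $t=0$ they are supported in $|z|\leqslant C\eta^2$. Hence
\begin{equation}\label{eq:ei}
\sup_t\int_\R\bigl(se_1^2+(1-s)e_2^2\bigr)\,dz\to0 .
\end{equation}
This gives the convergence of $\langle\Phi\rangle$. Indeed, $|s-s^*|\leqslant2\eta$,
all differences are supported in $|z|\leqslant Z$, and for $t\leqslant2\eta$ the
time change only matters in $|z|\leqslant C\eta^2$.

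\emph{Step 4. The defect.} The expression~\eqref{eq:G} is linear in
$(\rho_1,\rho_2)$, and its coefficients $D_iw_i$, $g$ and $\lambda_iU$ are
bounded. Thus $G=G^*+O(|e_1|+|e_2|)$, where $G^*$ is obtained by inserting
$\rho_i^*(\xi)$. The function $G^*$ is bounded and supported in
$|\xi|\leqslant C$. By Lemma~\ref{lem:layer}, it is $O(\eta)$ where
$s^*\in[5\eta,1-5\eta]$ and $t\geqslant2\eta$. At all other points either
$s(1-s)\leqslant5\eta$ or $t\leqslant2\eta$. Together with~\eqref{eq:ei}, this
shows that $\iint s(1-s)G^2\to0$.
\end{proof}

Now we can prove Theorem~\ref{thm:main}. Apply Theorem~\ref{thm:twofluid} to the
flows of Lemma~\ref{lem:reg}, and let $\eta\to0$ sufficiently slowly as
$\kappa\to0$. We use the functions $\Phi=\rho$, $\rho^{-1}$, $\rho^2$, $\rho w$
and $\rho w^2$. This gives (i) and (ii), and it shows that the averages of these
five quantities converge in $L^1$ to those of the layer, uniformly in $t$.

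Let $\Sigma(t)=[\rho]^{-1}\int(\bar\rho^*-r)\,dz$, where the integral is over the
mixing zone. It is a positive multiple of $t^2$. Since $E_p(0)\to0$, equations
\eqref{eq:Ep} and~\eqref{eq:moments} give
\[
E_p(t)\to\int_0^tgc\,\Sigma\,dt'=\frac{gtc\,\Sigma}4,\qquad
E_k(t)\to\frac{c^2\Sigma}2 .
\]
Hence $h\to\alpha_*Agt^2$ for some $\alpha_*>0$, and
\[
1-\delta(t)\to\frac{2c}{gt}=\frac{2q}{1+q}=1-\delta_* .
\]
The work of $\ff^\kappa$ tends to zero, so~\eqref{eq:Ek} gives
$E_d/E_p\to\delta_*$. Likewise $\theta$ and $H/(Agt^2)$ converge to constants
$\theta_*$ and $H_*$. Inside the zone $\bar\rho^*>r$, so $\theta_*<1$. Also
$\rho_-<\rho_1<\rho_2<\rho_+$ there, so $\theta_*>0$ and $H_*>0$. Since
$H(0)\to0$, the last limit in~\eqref{eq:anomaly} follows from~\eqref{eq:Ep}. By
scaling, the constants depend only on $A$ and $\delta_*$.

To compare the edges, take $\phi$ as the variable of integration in
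$\int(1/\phi-1)\,dr=0$. We obtain
\[
\int_{\phi(\rho_-)}^{\phi(\rho_+)}(1-\phi)\,\phi^{\frac1{2q}-2}\,d\phi=0 .
\]
Thus $1$ is the barycenter of the interval $[\phi(\rho_-),\phi(\rho_+)]$ for the
weight $\phi^{1/(2q)-2}$. It lies to the right of the midpoint if and only if the
weight is strictly increasing, that is, $q<1/4$. By~\eqref{eq:phi}
and~\eqref{eq:edges}, this says that $-\alpha_->\alpha_+$ if and only if
$\delta_*>3/5$.

Finally, normalize $\rho_\pm=1\pm A$ and write $r=1+A\zeta$ with
$|\zeta|\leqslant1$. As $A\to0$ we have $\phi=1+2qA\zeta+O(A^2)$ in $C^1$, and
therefore
\begin{gather*}
z=\frac{q^2}{1+q}Agt^2\bigl(\zeta+O(A)\bigr),\\
\bar\rho^*-r=qA^2(1-\zeta^2)+O(A^3),\qquad
F(\bar\rho^*)=A^2(1-\zeta^2)+O(A^3).
\end{gather*}
Hence $\theta_*\to1-q$, and the profile becomes linear with half-width
$q^2Agt^2/(1+q)$. So $\alpha_*$ and $\pm\alpha_\pm$ tend to $q^2/(1+q)$, which
equals both sides of~\eqref{eq:grea}.\qed

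\end{document}
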